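\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\bC{\mathcal{C}}
\def\bG{\mathcal{G}}
\def\sP{\mathcal{P}}
\def\sK{\mathcal{K}}
\def\sign{\operatorname{sign}}
\def\lk{\operatorname{lk}}
\def\Tr{\operatorname{Tr}}
\def\Ind{\operatorname{Ind}}
\def\Hom{\operatorname{Hom}}
\def\Ker{\operatorname{Ker}}

\begin{document}

\title[Torsion in the rational concordance group]
{Alexander Polynomials of Torsion Elements in the Rational Concordance Group of Knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

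\begin{abstract}
We prove a theorem of Fox--Milnor type for classical knots of finite order in the topological rational concordance group. If $z$ is a root of a symmetric irreducible factor of odd multiplicity in the Alexander polynomial of such a knot, then $\Q(z)$ contains an element $w$ with $w\bar w=-1$, some power of which is a power of~$z$. In particular, a knot in $S^3$ has infinite concordance order whenever $\Delta(t^2)$ is irreducible over~$\Q(i)$. We determine exactly which of Cha's mod~$2$ invariants are nonzero on torsion in dimension three, and show that every classical knot representing one of his torsion generators has infinite order. We also show that $\Delta(t^2)\doteq f(t)f(t^{-1})$ for every rationally slice knot. The proofs treat Casson--Gordon signatures as a function of invariant measures on the dual of the Alexander module.
\end{abstract}

\maketitle

\section{Introduction}

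The subject of this paper is torsion in the concordance groups of classical knots. We work in Cha's \emph{rational concordance group}~$\bC_1$~\cite{Cha}. Its elements are represented by knots in rational homology $3$-spheres, and two knots are identified when they cobound an annulus in a rational homology cobordism. A knot in $S^3$ which has finite order in the usual concordance group has finite order in~$\bC_1$, so each obstruction below applies to both groups. Our goal is to find out which Alexander polynomials a knot of finite order can have.

Manifolds are oriented and topological, and submanifolds are locally flat. The results hold in the smooth category too, since the obstructions are topological and the examples are smooth.

\subsection{Algebraic and geometric torsion}

Levine's algebraic concordance group is $\Z^\infty\oplus(\Z/2)^\infty\oplus(\Z/4)^\infty$~\cite{Lev}. Cha proved that its rational analogue $\bG_n$ has the same isomorphism type, and that in high odd dimensions its torsion is represented by knots of finite order \cite[Theorems 1.1 and~1.3]{Cha}. In those dimensions, therefore, finite order is a very weak condition on the Alexander polynomial.

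In $S^3$, the only known source of torsion is negative amphichirality, and Gordon asked whether all elements of order two arise in this way \cite[Problem~1.94]{Kirby}. The polynomial of a negative amphichiral knot is special. By Hartley and Kawauchi~\cite{HK,Hartley}, it satisfies
\begin{equation}\label{eq:HK}
\Delta(t^2)\doteq f(t)f(t^{-1}),\qquad f(-t)\doteq f(t^{-1}).
\end{equation}
These knots are rationally slice \cite{Kawauchi,DLS}. J.~Lee asked whether any knot in $S^3$ gives nontrivial torsion in the rational group, and pointed to the torsion of $\bG_1$ as the natural source of candidates~\cite{Lee}.

Livingston and Naik proved that certain knots of algebraic order four have infinite order, under a hypothesis on the homology of the double branched cover \cite{LN1,LN2}. For algebraic order two, the known results concern knots for which a secondary invariant can be computed. See Tamulis~\cite{Tamulis}, S.-G.~Kim~\cite{Kim} and Davis~\cite{Davis} for the integral group, and Lee~\cite{Lee} for the rational group. As far as we know, no Seifert matrix of algebraic order two has been shown to force infinite order.

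\subsection{Main results}

We consider knots $K$ whose $\Q/\Z$-valued self-linking vanishes. They form a subgroup $s\bC_1$ which contains all knots in~$S^3$. Such a knot has an Alexander polynomial $\Delta_K$ (see Section~\ref{sec:covers}). If $z$ is a root of a symmetric irreducible polynomial, the field $\Q(z)$ has the involution $\bar z=z^{-1}$.

\subsubsection*{Knots of finite order}

\begin{theorem}\label{thm:main}
Suppose $K$ has finite order in~$s\bC_1$. Let $p$ be a symmetric irreducible factor of $\Delta_K$ with odd multiplicity, and let $z$ be a root of~$p$. Then there is $w\in\Q(z)$ such that
\[
w\bar w=-1\qquad\text{and}\qquad w^a=z^b\ \text{ for some integers $a\ge1$ and $b$.}
\]
\end{theorem}

Condition \eqref{eq:HK} gives such a $w$ with $w^2=z$. Thus Theorem~\ref{thm:main} establishes, up to powers and roots of unity, the restriction on Alexander polynomials which an affirmative answer to Gordon's question would imply. It does so for every finite order, and without any hypothesis on the knot. The algebraic theory can at most supply the first equation; the second is a phenomenon of dimension three. The following consequences are easy to test.

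\begin{corollary}\label{cor:test}
Let $K$ and $p$ be as in Theorem~\ref{thm:main}.
\begin{enumerate}
\item $p(t^2)$ is reducible over~$\Q(i)$.
\item If $K$ lies in $S^3$ and $p$ is quadratic, then $p\doteq a^2t^2-(2a^2+1)t+a^2$ for some integer $a\ge1$.
\end{enumerate}
\end{corollary}

Part (2) is sharp, since these are the polynomials of the amphichiral knots $K_a$ of \cite[Section~4.3]{Cha}. It shows, for instance, that \emph{every} knot with polynomial $3t^2-7t+3$ has infinite order, although each has algebraic order two.

\subsubsection*{Comparison with the algebraic group}

Following \cite[Section~3.2]{Cha}, let $\sP$ be the set of sequences $\alpha=(\alpha_c)_{c\ge1}$ of algebraic numbers, each conjugate to its inverse, with $\alpha_{rc}^r=\alpha_c$. Every $\alpha\in\sP$ gives a homomorphism $e_\alpha\colon s\bC_1\to\bG_1\to\Z/2$. The field $\Q(\alpha)=\bigcup_c\Q(\alpha_c)$ has the involution $\bar\alpha_c=\alpha_c^{-1}$.

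\begin{theorem}\label{thm:classification}
The invariant $e_\alpha$ is nonzero on the torsion subgroup of $s\bC_1$ if and only if $\Q(\alpha)$ contains a root of unity $\zeta$ with $\zeta\bar\zeta=-1$. In that case it is nonzero on an element of order two.
\end{theorem}

\begin{corollary}\label{cor:cha}
Every classical knot which represents one of the generators of the summand $(\Z/2)^\infty\oplus(\Z/4)^\infty\subset\bG_1$ constructed in \cite[Section~3.5]{Cha} has infinite order in~$\bC_1$.
\end{corollary}

\subsubsection*{Rationally slice knots}

The group $\bG_1$ is a limit over the \emph{complexity} of a slice disk. Accordingly, it shows only that $\Delta_K(t^c)\doteq f(t)f(t^{-1})$ for some unspecified $c$ when $K$ is rationally slice. The known examples in $S^3$ all need $c\le2$ (compare~\cite{ALevine}). This is no accident.

\begin{theorem}\label{thm:slice}
If $K$ is rationally slice, then one may take $w^2=z$ in Theorem~\ref{thm:main}. Consequently $\Delta_K(t^2)\doteq f(t)f(t^{-1})$ for some~$f$.
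\end{theorem}

\begin{example}
By \cite[Sections 3.3 and~4.1]{Cha}, there is a knot in a rational sphere with polynomial $t^2+14t+1$. Any such knot is trivial in $\bG_1$, because
\[
t^8+14t^4+1=(t^4-2t^3+2t^2+2t+1)(t^4+2t^3+2t^2-2t+1)
\]
has no symmetric factor. It has infinite order, because $-1$ is not a norm from~$\Q(\sqrt3)$.
\end{example}

We remark that our results say nothing about factors of even multiplicity. They do not settle Gordon's question, nor Lee's question for knots in~$S^3$.

\subsubsection*{Method}

We average Casson--Gordon signatures~\cite{CG} over the circle and extend them to a function $F$ of invariant probability measures on the dual of the Alexander module. This is a von Neumann $\rho$-invariant~\cite{ChG,COT}; for related limits see \cite{Farber,Friedl}. We never compute~$F$. Instead we use three general facts about it.

First, $F$ is nondegenerate for every knot (Proposition~\ref{prop:nondegenerate}). A Casson--Gordon signature is quadratic in the character modulo $\Z$, whereas the points at which it jumps vary linearly under the Galois group, and the two effects cannot cancel. Second, this forces a metabolizer on which $F$ vanishes to match up pieces of the Alexander modules in pairs (Proposition~\ref{prop:pairing}). Playing the size of a metabolizer against the linking form is an idea of Livingston and Naik~\cite{LN1}. Third, an automorphism which preserves $F$ is multiplicatively dependent on the deck transformation (Proposition~\ref{prop:rigidity}). This step is in the spirit of Furstenberg's theorem on multiplication by $2$ and~$3$~\cite{Fur}.

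\section{Rational knots and infinite cyclic covers}\label{sec:covers}

Let $K$ be a knot with vanishing self-linking in a rational sphere, and let $M$ be its zero-surgery manifold \cite[Section~5.1]{Cha}. Let $\phi\colon\pi_1(M)\to\Z$ be the epimorphism which is positive on the meridian. Its value $c_K$ there is the complexity of~$K$. Write $\tilde M$ for the infinite cyclic cover, $t$ for the deck transformation, and $M_N=\tilde M/t^N$.

By Milnor~\cite{Milnor}, $H_*(\tilde M;\Q)$ is finite dimensional. The polynomial $\Delta_K$ is the characteristic polynomial of $t$ on $H_1(\tilde M;\Q)$, and $e_\alpha(K)$ is the multiplicity, modulo~$2$, of $\alpha_{c_K}$ as a root of~$\Delta_K$. Let $\Theta\subset M$ be a closed surface dual to $\phi$, lifted to~$\tilde M$. The cup product evaluated on $\Theta$ is a nonsingular $t$-invariant skew-symmetric form on $H^1(\tilde M;\Q)$~\cite{Milnor}. We denote it, and the dual form on $H_1(\tilde M;\Q)$, by $\langle\ ,\ \rangle$.

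\begin{lemma}\label{lem:X}
Suppose $K$ has finite order. Then there are a compact connected $4$-manifold $X$, whose boundary consists of copies $M_i$ of $M$ indexed by a nonempty set~$I$, and a homomorphism $\pi_1(X)\to\Z$ restricting to $\phi$ on each $M_i$, such that $H_*(\tilde X;\Q)$ is finite dimensional.

If $K$ is rationally slice, we may take $I=\Z/d$, with an orientation preserving homeomorphism $s$ of $\tilde X$ such that $s^d=t$ and $s(\tilde M_i)=\tilde M_{i+1}$.
\end{lemma}

\begin{proof}
Let $W$ be the exterior of a slice disk for $nK$ in a rational ball. Join $n$ copies of $M\times[0,1]$ along meridians by $n-1$ copies of $S^1\times D^2\times[0,1]$. This is a cobordism from $n$ copies of $M$ to~$\partial W$, and we let $X_0$ be its union with~$W$. A suitable generator of $H^1(X_0;\Z)\cong\Z$ restricts to $d\phi$ on each copy of $M$, for one integer $d>0$.

The space $W$ is a rational homology circle, so it is acyclic over $\Q(t)$~\cite{Milnor}. So are the other pieces of $X_0$ and their intersections, and hence so is~$X_0$. Let $X$ be the $d$-fold cyclic cover of $X_0$, and let $s$ generate the deck group of $\tilde X\to X_0$.
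\end{proof}

By Milnor duality for $\tilde X$, the kernel of $\bigoplus_iH_1(\tilde M_i;\Q)\to H_1(\tilde X;\Q)$ is a \emph{Lagrangian}, that is, a submodule equal to its own orthogonal complement.

\begin{lemma}\label{lem:circle}
If $K$ has finite order, every root $z$ of $\Delta_K$ with $|z|=1$ has even multiplicity.
\end{lemma}

\begin{proof}
The hermitian form $i\langle x,\bar y\rangle$ on the generalized $z$-eigenspace in $H_1(\tilde M;\C)$ is nonsingular. A sum of copies of it is metabolic, so its signature is zero and its dimension is even.
\end{proof}

In Sections~\ref{sec:states}--\ref{sec:pairing} we fix a primitive symmetric irreducible polynomial $p\in\Z[t]$ with no root on the unit circle, and a root $z$ of~$p$. Let $A$ be the $p$-primary part of $H_1(\tilde M;\Q)$. It is an orthogonal summand, and we regard it also as a quotient. We call a prime $q$ \emph{good} if $H_*(M;\mathbb F_q(t))=0$. All but finitely many primes are good.

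\section{States on Alexander modules}\label{sec:states}

A \emph{module} will mean a finitely generated $\Q[t^{\pm1}]$-module annihilated by a power of~$p$. A \emph{lattice} is a finitely generated $\Z[t^{\pm1}]$-submodule $L$ of a module. Since $p$ is primitive, $L/nL$ is finite for all $n\ge1$. Hence a character of $L$ of finite order is periodic under~$t$.

For a module $V$, let $V_{(q)}$ be the localization at the prime $q$ of a lattice spanning~$V$. For large $q$, it is a free $\Z_{(q)}$-module of finite rank, and it respects any given finite collection of homomorphisms, exact sequences and changes of lattice. A \emph{$q$-character} of $V$ is a character of $V_{(q)}$ whose order is a power of~$q$.

A \emph{state} on $V$ is a $t$-invariant positive definite function $\tau\colon V\to\C$ with $\tau(0)=1$. Equivalently, it is the Fourier transform of a $t$-invariant probability measure on the compact dual group~$\hat V$. Convergence of states is pointwise. States can be pulled back and multiplied; the product corresponds to convolution. A state $\tau$ on a $t$-invariant subgroup extends by zero to a state~$\tau^0$. For a periodic character $x$, we write $[x]$ for the average of its $t$-orbit, extended by zero if necessary. We identify a state on a quotient of $V$ with its pullback to~$V$.

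\begin{definition}
A state is \emph{generic} if the zero set in $\hat V$ of every nonzero trigonometric polynomial has measure zero. A state $\tau$ is \emph{tame} if there are a generic state $\sigma$ on a quotient of $V$ and a good prime $q$ such that, on every lattice, $\tau$ is the product of $\sigma$ and a finite convex combination of characters of $q$-power order.
\end{definition}

For example, the constant state $1$ is tame. So is the indicator function $1_S$ of a submodule $S$, which comes from Haar measure on the dual of~$V/S$. So is $[\chi]\sigma$, for a $q$-character $\chi$ with $q$ large and $\sigma$ as above.

\begin{lemma}\label{lem:closure}
Genericity and tameness are preserved by restriction to a submodule and by extension by zero from a submodule. Tameness is preserved by pullback. The product of a generic state with any state is generic.
\end{lemma}

\begin{proof}
The assertions on restrictions and pullbacks are immediate, and the one on products follows from Fubini's theorem.

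Let $\sigma$ be generic on $S\subset V$. The measure of $\sigma^0$ is Haar measure on the fibers of $\hat V\to\hat S$, which are cosets of a connected group. A nonzero trigonometric polynomial is nonzero on almost every fiber, so $\sigma^0$ is generic. For tameness it remains to note that a character of $L\cap S$ of order $q^k$ extends to one of the same order on~$L$, because $L/(L\cap S)$ is torsion-free.
\end{proof}

The next two lemmas use a standard consequence of the absence of roots on the unit circle: any power $f$ of $p$ is invertible in the convolution algebra~$\ell^1(\Z)$. This is the basis of the theory of homoclinic points~\cite{LS}, and the first lemma is a case of the density of periodic measures~\cite{Sigmund}. Observe that, for suitable $f$ and $r$, we can embed $V$ in $(\Q[t^{\pm1}]/f)^r$ so that a given lattice lands in $L_f^r$, where $L_f=\Z[t^{\pm1}]/f$.

\begin{lemma}\label{lem:periodic}
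On any lattice, a state is a limit of finite convex combinations of states $[x]$, with $x$ of finite order.
\end{lemma}

\begin{proof}
After extending by zero we may assume that the lattice is~$L_f^r$. We treat $r=1$; in general one does the same in each coordinate. Write a character as $x(t^n)=e^{2\pi ix_n}$ with $x_n\in[0,1)$. Then $e=f(t^{-1})*(x_n)$ is a sequence of integers, bounded independently of $x$, and $(x_n)=f(t^{-1})^{-1}*e$.

Replace $e$ by the $N$-periodic sequence which agrees with it on $[0,N)$. This gives a character $x^{(N)}$ of the finite group $L_f/(t^N-1)L_f$. For each $a\in L_f$, the average of $|x^{(N)}(t^na)-x(t^na)|$ over $0\le n<N$ tends to zero uniformly in~$x$. Hence the integral of $[x^{(N)}]$ against the measure of the state converges to the state.
\end{proof}

\begin{lemma}\label{lem:noise}
\begin{enumerate}
\item Every module has generic states $\eta_j$ converging to~$1$.
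\item Suppose the module is a number field $\Q(z,\beta)$ on which $t$ acts as~$z$, where $z$ and $\beta$ are multiplicatively independent. Then the $\eta_j$ can be chosen so that $\lim_{k\to\infty}\eta_j(\beta^ka)=0$ for each $j$ and each $a\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $a\in L_f$, let $\theta_n(a)\in\R/\Z$ be the $n$th coefficient of $a/f\in\ell^1(\Z)$. Each $\theta_n$ is a homomorphism, and $\theta_n(a)\to0$ as $|n|\to\infty$. If $a\ne0$, then infinitely many $\theta_n(a)$ are nonzero; otherwise $a/f$ would be a Laurent polynomial, and it would be integral by Gauss' lemma. Put
\[
\psi(a)=\sum_n\bigl(1-\cos2\pi\theta_n(a)\bigr),
\]
and define $\psi$ on $L_f^r$ by adding over the coordinates. For $\varepsilon>0$, the function $e^{-\varepsilon\psi}$ is a $t$-invariant product of Fourier transforms of compound Poisson measures. Let $\eta^\varepsilon$ be its extension by zero to $(\Q[t^{\pm1}]/f)^r$. Note that $\eta^\varepsilon=\eta^{\varepsilon/2}\eta^{\varepsilon/2}$.

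Let $x$ be a random character with law $\eta^\varepsilon$. We claim that $x(a)$ has no atoms when $a\ne0$. After passing to a multiple we may assume $a\in L_f^r$. Choose $J$ of the numbers $\theta_n$ attached to a nonzero coordinate of $a$, with distinct absolute values in $(0,\frac14)$. As functions of $k\in\Z$, the corresponding $\cos2\pi k\theta_n$ are orthogonal in the mean, with mean square~$\frac12$. By Chebyshev's inequality, $\psi(ka)\ge J/2$ outside a set of $k$ of upper density at most~$2/J$. So the mean of $|\eta^\varepsilon(ka)|^2$ is at most $e^{-\varepsilon J}+2/J$. Since $J$ is arbitrary, Wiener's lemma proves the claim.

Next we show, for all $\varepsilon$, that a nonzero trigonometric polynomial $g(x)=\sum c_ax(a)$ vanishes with probability zero. We use induction on the number of terms. We may assume that there are at least two terms and that $c_0\ne0$. Let $x_1,x_2,y$ be independent with law $\eta^{\varepsilon/2}$. If $g(x_1y)=0$ with positive probability, then by the Cauchy--Schwarz inequality $g(x_1y)=g(x_2y)=0$ with positive probability. But
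\[
g(x_1y)-g(x_2y)=\sum_{a\ne0}c_a\bigl(x_1(a)-x_2(a)\bigr)y(a)
\]
is a polynomial in $y$ with fewer terms, whose coefficients are almost surely nonzero by the claim. This contradicts the induction hypothesis. Hence $\eta^\varepsilon$ is generic. Composing it with multiplication by $j!$, and letting $\varepsilon\to0$ fast enough, we obtain~(1).

For (2), take $f=p$ and identify $L_f^r$ with $\bigoplus\Z[z^{\pm1}]e_l$, for a basis $(e_l)$ of the field over~$\Q(z)$. Suppose $b\in L_f$ and $\psi(b)\le R$. The representatives in $[-\frac12,\frac12]$ of the $\theta_n(b)$ form a sequence $y$ with $\|y\|_2^2\le R/8$. Moreover $f*y$ is an integral Laurent polynomial representing $b$, and $\|f*y\|_2\le\|f\|_1\|y\|_2$. So $b$ is a sum of boundedly many terms $\pm z^n$.

Therefore, if $\eta^\varepsilon(\beta^ka)$ does not tend to zero, then for infinitely many $k$ we have an equation
\[
1=\sum_{j=1}^m\pm\frac{e_{l_j}}{a}\,z^{n_j}\beta^{-k}
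\]
with $m$ bounded. We may assume that no subsum vanishes. An equation $y_1+\dots+y_m=1$ has only finitely many solutions without vanishing subsums in a finitely generated subgroup of the multiplicative group of a number field \cite{Evertse,vdPS}. So $z^{n_1}\beta^{-k}$ takes finitely many values, contrary to independence. (Compare~\cite{SS}.)
\end{proof}

\section{Limits of Casson--Gordon signatures}\label{sec:signatures}

\subsection{Acyclicity}

Let $Y$ be a compact connected manifold, $\pi=\pi_1(Y)$, and $\pi'$ the kernel of an epimorphism $\pi\to\Z$. Suppose a $t$-equivariant homomorphism from $\pi'$ to a module $V$ is given. A state $\tau$ on $V$, pulled back to $\pi'$ and extended by zero, is a positive trace on~$\C\pi$. Let $b_i(Y;\tau)$ be the $L^2$-Betti numbers with coefficients in the associated finite von Neumann algebra~\cite{Luck}. They equal $\inf_k\tau\bigl((1-\Delta_i/C)^k\bigr)$, where $\Delta_i$ is the cellular Laplacian and $C$ is large. Hence they are affine and upper semicontinuous in~$\tau$.

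A character $x$ fixed by $t^N$ has a circle of extensions $x_\omega$, $\omega\in S^1$, to the fundamental group of the $N$-fold cyclic cover~$Y_N$. The trace $[x]$ is the average over $\omega$ of the normalized characters of the induced representations $\Ind x_\omega$.

\begin{lemma}\label{lem:acyclic}
All $b_i(Y;\tau)$ vanish in each of the following cases.
\begin{enumerate}
\item $H_*(Y;\Q(t))=0$ and $\tau$ is generic.
\item $Y=M$, $V=A$ and $\tau$ is tame.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\chi$ be a unitary character of $\pi$ with $H_*(Y;\chi\otimes\C(t))=0$, and let $\sigma$ be a generic state on a quotient $V'$ of~$V$. We show that $b_i(Y;\chi\sigma)=0$, which includes~(1).

The group $\Gamma=\pi/\Ker(\pi'\to V')$ is an extension of $\Z$ by a torsion-free abelian group. So $\C\Gamma$ is an Ore domain, with skew field of fractions~$\sK$. The representation of $\Gamma$ defined by $\sigma$ is a direct integral of copies of $\ell^2(\Z)$ over the dual of~$V'$. On almost every fiber, a nonzero element of $\C\Gamma$ acts as a band matrix whose outermost diagonals have no zero entry. Its kernel there has bounded finite dimension. By invariance of the measure under $t$, the kernel has von Neumann dimension zero.

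Thus $\sK$ embeds in the algebra of affiliated operators, and $b_i(Y;\chi\sigma)=\dim_\sK H_i(Y;\chi\otimes\sK)$. This number does not depend on the generic state~$\sigma$. Letting $\sigma\to1$ by Lemma~\ref{lem:noise}, semicontinuity bounds it by $\dim H_i(Y;\chi\otimes\C(t))=0$.

For (2), write $\tau=\sigma\sum c_j\chi_j$ on the image of $\pi'$, and choose $N$ such that $t^N$ fixes every~$\chi_j$. Extend $\chi_j$ to a character of $\pi_1(M_N)$ of $q$-power order. Modulo the prime over $q$ it becomes trivial. As $q$ is good, it follows that
\begin{equation}\label{eq:modq}
H_*(M_N;\chi_j\otimes\C(t^N))=0.
\end{equation}
Hence $Nb_i(M;\tau)=\sum c_jb_i(M_N;\chi_j\sigma)=0$.
\end{proof}

\subsection{The signature function}

For a closed $3$-manifold $Y$ and a finite dimensional unitary representation $\gamma$ of its fundamental group, let $\rho(Y,\gamma)=\eta(\gamma)-\dim\gamma\cdot\eta(1)$. Here $\eta(\gamma)$ is the eta invariant of the twisted odd signature operator~$D_\gamma$. We use two facts from~\cite{APS}.

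\begin{enumerate}
\item[($\rho1$)] If $\gamma$ is defined on a compact $4$-manifold $Z$, then $\rho(\partial Z,\gamma)=\dim\gamma\cdot\sign Z-\sign_\gamma Z$. This holds for topological $Z$, since $Z$ becomes smoothable after connected sum with a closed simply connected manifold \cite[Section~8.6]{FQ}.
\item[($\rho2$)] For a character $\chi$ of finite order, $\rho(Y,\chi)\equiv\pm2\lambda(\chi)\bmod\Z$, with a universal sign. Here $\lambda(\chi)\in\Q/\Z$ is the cup product of $\chi$ with its Bockstein, evaluated on~$[Y]$. Along a path of characters, $\rho$ is constant modulo $\Z$, and it is locally constant where $H^*(Y;\chi)=0$. At an isolated point where this fails, it jumps by an integer of absolute value at most $2\dim H^*(Y;\chi)$.
\end{enumerate}

For a character $x$ of the image of $\pi_1(\tilde M)$ in $A$ which is fixed by $t^N$, put
\[
r([x])=\frac1N\int_{S^1}\rho(M,\Ind x_\omega)\,d\omega ,
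\]
where the circle has measure one. We now extend $r$ to all tame states. Fix a metric on $M$. Then
\[
\eta(\gamma)=\pi^{-1/2}\int_0^\infty u^{-1/2}\Tr\bigl(D_\gamma e^{-uD_\gamma^2}\bigr)\,du ,
\]
and cutting off the integral at $u=T$ makes an error of at most $\Tr e^{-TD_\gamma^2}$. Express the kernels as sums over $\pi_1(M)$ of kernels on the universal cover. By the Gaussian off-diagonal estimates, both the truncated $\rho$-invariant and $\Tr e^{-TD_\gamma^2}$ have the form $\sum_gc(g)\operatorname{tr}\gamma(g)$, with $c\in\ell^1(\pi_1(M))$ independent of~$\gamma$.

Replacing $\operatorname{tr}\gamma$ by $\tau$ in these two sums defines continuous affine functions $r_T(\tau)$ and $h_T(\tau)$ on all states. We have
\begin{equation}\label{eq:tail}
|r(\tau)-r_T(\tau)|\le h_T(\tau)
\end{equation}
for $\tau=[x]$, and hence for convex combinations of these. By Lemma~\ref{lem:periodic}, $|r_T-r_{T'}|\le h_T+h_{T'}$ on all states.

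As $T\to\infty$, $h_T(\tau)$ tends to the von Neumann dimension of the space of harmonic forms of even degree. By the de Rham theorem for von Neumann coefficients \cite{BFKM,Shubin}, this is $b_0(M;\tau)+b_2(M;\tau)$, which is zero when $\tau$ is tame. So for tame $\tau$ we may define $r(\tau)=\lim_Tr_T(\tau)$. This agrees with the previous definition where both apply, and \eqref{eq:tail} continues to hold. We put
\[
F(\tau)=r(\tau)-r(1).
\]

\begin{lemma}\label{lem:continuity}
Suppose $\tau_n\to\tau$, where $\tau$ is tame and each $\tau_n$ is either tame or a convex combination of states $[x]$. Then $r(\tau_n)\to r(\tau)$.
\end{lemma}

\begin{proof}
By \eqref{eq:tail}, $\limsup_n|r(\tau_n)-r(\tau)|\le2h_T(\tau)$ for every~$T$.
\end{proof}

\begin{proposition}\label{prop:vanishing}
Let $X$ be as in Lemma~\ref{lem:X}, and let $P$ be the kernel of $A^I\to H_1(\tilde X;\Q)$. Then for every tame state $\tau$ on $A^I/P$,
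\[
\sum_{i\in I}F(\tau_i)=0,
\]
where $\tau_i$ is the pullback of $\tau$ to the $i$th copy of~$A$.
\end{proposition}

\begin{proof}
The module $A^I/P$ embeds in the $p$-primary part of $H_1(\tilde X;\Q)$, which is a quotient of $H_1(\tilde X;\Q)$. Suppose first that $\tau$ is generic, and extend it by zero. On the image of $\pi_1(\tilde X)$, approximate it by convex combinations $\tau^{(n)}$ as in Lemma~\ref{lem:periodic}. Applying ($\rho1$) to the induced representations and averaging, we obtain
\[
\Bigl|\sum_ir(\tau_i^{(n)})-\sign X\Bigr|\le b_2(X;\tau^{(n)}).
\]
The right side tends to zero, by Lemma~\ref{lem:acyclic}(1) and semicontinuity. By Lemma~\ref{lem:continuity}, $\sum_ir(\tau_i)=\sign X$.

For tame $\tau$, apply this to the generic states $\tau\eta_j$ and let $j\to\infty$. Finally subtract the equation for $\tau=1$.
\end{proof}

\subsection{Nondegeneracy}

\begin{proposition}\label{prop:nondegenerate}
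Let $R\subset S$ be submodules of $A$ with $R^\perp\not\subset S$. Then for every large prime $q$ there are $q$-characters $\chi,\chi'$ of $A/R$ which agree on $S/R$ and satisfy $F([\chi])\ne F([\chi'])$.
\end{proposition}

\begin{proof}
Let $q$ be a large odd prime. The free $\Z_q$-module $H=\Hom(A_{(q)},\Z_q)$ lies in $H^1(\tilde M;\Z_q)$. Choose $N_0$ with $t^{N_0}\equiv1\bmod q$ on $H$, and let $\ell$ be the $q$-adic logarithm of~$t^{N_0}$. It is skew-adjoint, and it preserves the annihilator of every submodule. It is invertible over $\Q_q$, because no root of $p$ is a root of unity. So
\[
Q(\xi)=\langle\ell\xi,\xi\rangle
\]
is the quadratic form of a symmetric bilinear form on~$H$.

The hypothesis $R^\perp\not\subset S$ says that the annihilators of $R$ and $S$ are not orthogonal. Therefore we can find $\xi,\xi'\in H$ which vanish on $R$, agree on $S$, and satisfy $Q(\xi)\ne Q(\xi')$. For $k\ge1$, put $N=N_0q^k$ and
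\[
\chi=\exp(2\pi i\,\xi/q^k),\qquad\chi'=\exp(2\pi i\,\xi'/q^k).
\]
They are fixed by~$t^N$. Extend them to $\pi_1(M_N)$ by sending a fixed lift of $t^N$ to~$1$. We will show that, for large $k$, some $a$ prime to $q$ has $F([\chi^a])\ne F([\chi'^a])$.

First we compute $\lambda(\chi)$ on~$M_N$. In the Wang sequence of $\tilde M\to M_N$, the Bockstein of $\chi$ is, up to sign, the image of $q^{-k}(t^N-1)\xi$ under $H^1(\tilde M;\Z_q)\to H^2(M_N;\Z_q)$. This map is restriction to $\Theta$ followed by the Gysin map. Since $t^N-1\equiv q^k\ell\bmod q^{2k}$, we get
\[
\lambda(\chi)=\pm q^{-2k}\langle(t^N-1)\xi,\xi\rangle=\pm q^{-k}Q(\xi)\quad\text{in }\Q_q/\Z_q.
\]
The same holds for $\chi'$. So the order of $\delta=2\lambda(\chi)-2\lambda(\chi')$ tends to infinity with~$k$.

Next we bound the jumps. By \eqref{eq:modq}, $H_*(\tilde M;\chi)$ is finite dimensional. Translating cycles for a basis by powers of $t^N$, we see that every class is represented on each side of~$\Theta$. By the Mayer--Vietoris sequence, $H_*(\Theta;\chi)\to H_*(\tilde M;\chi)$ is onto. Thus $\dim H_*(\tilde M;\chi)$ is bounded by a constant depending only on~$M$. The same is true for all powers of $\chi$ and~$\chi'$.

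Let $E(\chi)$ be the set of eigenvalues of $t^{\pm N}$ on $H_*(\tilde M;\chi)$. By the Wang sequence and ($\rho2$), the step function $\omega\mapsto\rho(M_N,\chi_\omega)$ jumps only at points $\omega_j\in E(\chi)$, by bounded integers~$J_j$. Consequently
\[
\exp\Bigl(2\pi i\int\rho(M_N,\chi_\omega)\,d\omega\Bigr)=\exp\bigl(\pm4\pi i\lambda(\chi)\bigr)\prod_j\omega_j^{-J_j}.
\]
Also $\rho(M,\Ind\chi_\omega)-\rho(M_N,\chi_\omega)$ is independent of $\chi$ and $\omega$, and $\lambda(\chi^a)=a^2\lambda(\chi)$.

Now suppose $F([\chi^a])=F([\chi'^a])$ for every $a$ prime to~$q$. Then $\exp(2\pi i\,a^2\delta)$ is a product of boundedly many elements of $E(\chi^a)\cup E(\chi'^a)$. Apply an automorphism of $\overline\Q$ which sends $\exp(2\pi i\,a/q^k)$ to $\exp(2\pi i/q^k)$. It carries $E(\chi^a)$ to $E(\chi)$ and $E(\chi'^a)$ to $E(\chi')$. Hence $\exp(2\pi i\,a\delta)$ is a product of boundedly many elements of $E(\chi)\cup E(\chi')$.

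The number of such products is bounded independently of~$k$. The number of values of $\exp(2\pi i\,a\delta)$ is not. This contradiction completes the proof.
\end{proof}

\section{The structure of null Lagrangians}\label{sec:pairing}

This section uses only the following properties of~$F$.

\begin{definition}
A \emph{signed module} is a module $V$ with a nonsingular $t$-invariant skew-symmetric form and a real function $F$ on its tame states, such that $F(1)=0$ and:
\begin{enumerate}
\item[(S1)] $F(\tau_n)\to F(\tau)$ whenever $\tau_n\to\tau$ and all these states are tame;
\item[(S2)] Proposition~\ref{prop:nondegenerate} holds with $V$ in place of~$A$.
\end{enumerate}
Isomorphisms are required to preserve the form and~$F$. Changing the sign of both gives~$-V$.
\end{definition}

Thus $A$ is a signed module. By (S2), if $F$ on tame states of $V/R$ depends only on their restriction to $S/R$, then $R^\perp\subset S$.

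We call a submodule $R\subset R^\perp$ \emph{null} if $F$ on tame states of $V/R$ depends only on their restriction to $R^\perp/R$. Then $R^\perp/R$ is a signed module, with $F(\tau)$ defined as the value on any tame extension to $V/R$. Indeed, (S1) follows by using $\tau^0$, and (S2) follows by restricting characters. We call a Lagrangian $P\subset V^I$ a \emph{null Lagrangian} if it satisfies the conclusion of Proposition~\ref{prop:vanishing}.

\begin{lemma}\label{lem:reduction}
Let $R$ be a maximal null submodule of $V$, and $V'=R^\perp/R$. Then $V'$ has no nonzero null submodule. If $V^I$ has a null Lagrangian, so does~$V'^I$.
\end{lemma}

\begin{proof}
The preimage of a null submodule of $V'$ is null in $V$, which proves the first assertion.

Let $P$ be a null Lagrangian and put $\mathbf R=R^I$. The image $P'$ of $P\cap\mathbf R^\perp$ in $V'^I$ is a Lagrangian, and $V'^I/P'$ embeds in $V^I/(P+\mathbf R)$. Extend a tame state $\tau$ on $V'^I/P'$ by zero and pull it back to $V^I/P$. On the $i$th copy of $V$ we obtain a tame state of $V/R$ which restricts to $\tau_i$ on~$V'$. So $\sum F(\tau_i)=0$.
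\end{proof}

A \emph{splitting} of $V$ is an orthogonal decomposition $V=\bigoplus D_j$ into submodules such that $F(\tau)=\sum_jF_j(\tau|_{D_j})$ for some functions~$F_j$. Normalized by $F_j(1)=0$, the function $F_j$ is the value of $F$ on the pullback under the projection to~$D_j$. It makes $D_j$ a signed module. To check (S2) for $R\subset S\subset D_j$, apply it in $V$ to $R\subset S\oplus D_j^\perp$.

\begin{lemma}\label{lem:atoms}
Every signed module has a splitting which refines all others.
\end{lemma}

\begin{proof}
Let $(D_j,F_j)$ and $(D'_k,F'_k)$ be splittings. For a tame state $\sigma$ on $D_j$, compute $F(\sigma^0)$ in both ways. Up to an additive constant, this gives
\[
F_j(\sigma)=\sum_kF'_k\bigl((\sigma|_{D_j\cap D'_k})^0\bigr).
\]
So $F$ is a sum of functions of the restrictions to the $D_j\cap D'_k$. By (S2) with $R=0$, these intersections span $V$, and hence they form a splitting. It follows that a splitting with the largest number of nonzero summands refines every splitting.
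\end{proof}

We call the summands of this finest splitting the \emph{atoms} of~$V$. The atoms of a summand $D$ of a splitting are the atoms of $V$ contained in $D$, because any splitting of $D$ extends to one of~$V$.

\begin{proposition}\label{prop:pairing}
Let $P\subset V^I$ be a null Lagrangian, and $B=V^I/P$. Write $V_i$ for the $i$th copy of $V$, and put
\[
P_i=P\cap V_i,\qquad B_i=V_i/P_i\subset B,\qquad D_{ij}=B_i\cap B_j\quad(i\ne j).
\]
Then $P_i$ is null, and $P_i^\perp/P_i=\bigoplus_{j\ne i}D_{ij}$ is a splitting. With the structures induced from $V_i$ and $V_j$ respectively, $D_{ij}=-D_{ji}$.
\end{proposition}

\begin{proof}
Let $\tau$ be a tame state on~$B_i$. The null condition for its extension by zero to $B$ reads
\begin{equation}\label{eq:pair}
F(\tau)=-\sum_{j\ne i}F\bigl((\tau|_{D_{ij}})^0\bigr),
\end{equation}
where the $j$th term is evaluated on~$B_j$. So $F(\tau)$ depends only on the restriction of $\tau$ to $S_i=\sum_jD_{ij}$. By (S2), $S_i\supset P_i^\perp/P_i$.

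Put $v=\dim V$ and $r_i=\dim P_i$, so that $\dim B_i=v-r_i$ and $\dim S_i\ge v-2r_i$. Order $I$ in any way, and let $S_i^-=\sum_{j<i}D_{ij}$ and $S_i^+=\sum_{j>i}D_{ij}$. Building up $B=\sum B_i$ in increasing or in decreasing order gives $\dim B\le\sum_i(\dim B_i-\dim S_i^{\mp})$. Adding the two inequalities,
\[
|I|v=2\dim B\le\sum_i\bigl(2v-2r_i-\dim S_i^--\dim S_i^+\bigr)\le\sum_i\bigl(2v-2r_i-\dim S_i\bigr)\le|I|v.
\]
Thus equality holds throughout. In particular $S_i=P_i^\perp/P_i$, so $P_i$ is null. Also $S_i^-\cap S_i^+=0$ for every ordering. Taking $j$ to be the only index below $i$, we see that the sum $\sum_jD_{ij}$ is direct.

An element $x\in D_{ij}$ has lifts $x_i\in V_i$ and $x_j\in V_j$, and $x_i-x_j\in P$. Let $y\in D_{ik}$. Since $P$ is isotropic, $\langle x_i,y_i\rangle=0$ if $k\ne j$, and $\langle x_i,y_i\rangle=-\langle x_j,y_j\rangle$ if $k=j$. So the decomposition is orthogonal, it is a splitting by \eqref{eq:pair}, and the two forms on $D_{ij}$ are opposite.

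Finally, apply the null condition to $\sigma^0$, for a tame state $\sigma$ on~$D_{ij}$. This submodule meets every other $D_{kl}$ trivially. So the sum of the two functions on $D_{ij}$ is constant, and it is zero at $\sigma=1$.
\end{proof}

\begin{proposition}\label{prop:rigidity}
Let $v$ be an automorphism of a signed module~$U$. Then every eigenvalue $\beta$ of $v$ on the generalized $z$-eigenspace of $t$ satisfies $\beta^a=z^b$ for some $a\ge1$ and $b\in\Z$.
\end{proposition}

\begin{proof}
Since $z$ is not a root of unity, it suffices to show that $z$ and $\beta$ are multiplicatively dependent. Suppose they are not. As a module over the commutative ring $\Q[t,v]$, $U$ has a quotient $U/S\cong\Q(z,\beta)$. Let $\eta_j$ be the states on it given by Lemma~\ref{lem:noise}(2).

Choose a prime $q$ so large that $v$ preserves $U_{(q)}$ and (S2) applies to $0\subset S$. We obtain $q$-characters $\chi,\chi'$ which agree on $S$, with $F([\chi])\ne F([\chi'])$. Some power $v^m$ with $m>0$ fixes both. As $k\to\infty$, the states $\eta_j\circ v^{mk}$ converge to~$1_S$. By invariance of $F$ and (S1),
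\[
F([\chi]\eta_j)=F\bigl([\chi]\cdot(\eta_j\circ v^{mk})\bigr)\longrightarrow F([\chi]1_S).
\]
Thus $F([\chi]\eta_j)=F([\chi]1_S)$, and letting $j\to\infty$ gives $F([\chi])=F([\chi]1_S)$. The same holds for~$\chi'$. But $[\chi]1_S=[\chi']1_S$, a contradiction.
\end{proof}

\section{Knots of finite order}

By the \emph{length} of a module we mean its length over $\Q[t^{\pm1}]$. It equals the dimension of its generalized $z$-eigenspace. The length of $A$ is the multiplicity of $p$ in $\Delta_K$, and passing from $V$ to $R^\perp/R$ does not change the parity of the length.

Suppose $U$ is a module with a nonsingular form, and $u$ is a module automorphism with $\langle ux,uy\rangle=-\langle x,y\rangle$. Let $w\in\Q(z)$ be the determinant of $u$ on the generalized $z$-eigenspace. Its determinant on the generalized $z^{-1}$-eigenspace is~$\bar w$. These two spaces are dual under the form, so
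\begin{equation}\label{eq:det}
w\bar w=(-1)^{\operatorname{length}U}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:circle}, $p$ has no root on the unit circle, so the preceding sections apply. By Proposition~\ref{prop:vanishing}, $A^I$ has a null Lagrangian. By Lemma~\ref{lem:reduction}, there is a signed module $V$ of odd length, with no nonzero null submodule, such that $V^I$ has a null Lagrangian.

In Proposition~\ref{prop:pairing} all $P_i$ are then zero. So $V_i=\bigoplus_jD_{ij}$ is a splitting, and $D_{ij}=-D_{ji}$. Hence the atoms of all the copies $V_i$ are matched in pairs, with each atom isomorphic to the negative of its partner. Counting atoms in $V^I$ and dividing by $|I|$, we find that for every signed module $U$, the module $V$ has as many atoms isomorphic to $U$ as to~$-U$.

The number of atoms of $V$ of odd length is odd. So one of them, say $U$, admits an isomorphism $u\colon U\to-U$. Let $w$ be its determinant as above. Then $w\bar w=-1$ by~\eqref{eq:det}. Since $u^2$ is an automorphism of $U$, Proposition~\ref{prop:rigidity} shows that each eigenvalue of $u$ on the generalized $z$-eigenspace has a positive power which is a power of~$z$. The same is true of their product~$w$.
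\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:slice}]
Let $p$ have odd multiplicity. Take $I=\Z/d$ and $s$ as in Lemma~\ref{lem:X}, and apply Proposition~\ref{prop:pairing} to the null Lagrangian in~$A^I$. The map $s$ acts on $B\subset H_1(\tilde X;\Q)$. It carries $B_i$ to $B_{i+1}$, and $P_i^\perp/P_i$ isometrically to $P_{i+1}^\perp/P_{i+1}$. So $s^{-j}D_{0,j}=D_{0,-j}$.

The module $\bigoplus_{j\ne0}D_{0,j}$ has odd length. Hence $d$ is even and $D=D_{0,d/2}$ has odd length~$l$. The map $u=s^{d/2}$ preserves $D$, reverses its form, and satisfies $u^2=t$. Its determinant $w$ satisfies $w\bar w=-1$ and $w^2=z^l$. Multiplying $w$ by a power of $z$, we obtain $w^2=z$.

If $f$ is the minimal polynomial of $w$, then $p(t^2)\doteq f(t)f(-t)$. Since $\bar w=-w^{-1}$, we have $f(-t)\doteq f(t^{-1})$. The remaining factors of $\Delta_K$ occur in pairs $g(t)g(t^{-1})$, and the last assertion follows.
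\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:test}]
(1) If $i\in\Q(z)$, then $p$ itself is reducible over~$\Q(i)$. Suppose $i\notin\Q(z)$. The group generated by $w$ and $z$ is the product of a finite group of roots of unity and an infinite cyclic group~$\langle y\rangle$. The homomorphism $x\mapsto x\bar x$ maps it onto $\{\pm1\}$. Each root of unity in $\Q(z)$ is $\pm1$ times one of odd order, and so those in our group lie in the kernel. Hence $y\bar y=-1$.

As $z\bar z=1$, it follows that $z$ is a root of unity times an even power of~$y$. So $z=\pm x^2$ for some $x\in\Q(z)$. Thus $z$ is a square in $\Q(z,i)$, and $p(t^2)$ is reducible over~$\Q(i)$.

(2) Since $p(1)=\pm1$, we have $p\doteq nt^2-(2n+1)t+n$ for an integer~$n$. By Lemma~\ref{lem:circle}, $n>0$. So $\Q(z)$ is real and $z>0$, and the above gives $z=x^2$ with $x\bar x=\pm1$. Now $z+z^{-1}=2+1/n$, and $x+\bar x$ is rational. If $x\bar x=1$, then $(x+\bar x)^2=(4n+1)/n$. This makes $4n+1$ a square, contrary to the irreducibility of~$p$. So $x\bar x=-1$ and $(x+\bar x)^2=1/n$, which shows that $n$ is a square.
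\end{proof}

\begin{proof}[Proof of the only if part of Theorem~\ref{thm:classification}]
Suppose $K$ has finite order and $e_\alpha(K)\ne0$. Apply Theorem~\ref{thm:main} to $z=\alpha_{c_K}$, and put $\zeta=w\,\alpha_{ac_K}^{-b}$. Then $\zeta^a=1$ and $\zeta\bar\zeta=-1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cha}]
By \cite[Sections 3.3 and~3.5]{Cha}, each generator has $e_\alpha\ne0$ for some $\alpha$ with the following property. For some $c$, the number $\alpha_c$ is a root of a quadratic polynomial $g$ with positive real roots, and $g(t^r)$ is irreducible for all~$r$. Every field $\Q(\alpha_{rc})$ then has a real embedding. So the only roots of unity in $\Q(\alpha)$ are $\pm1$, and neither satisfies $\zeta\bar\zeta=-1$.
\end{proof}

\section{Realization by amphichiral knots}

It remains to construct the knots of order two in Theorem~\ref{thm:classification}. They are negative amphichiral, by a symmetry whose order is a power of two and at least four.

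\begin{proof}[Proof of the if part of Theorem~\ref{thm:classification}]
Suppose $\zeta\in\Q(\alpha)$ is a root of unity with $\zeta\bar\zeta=-1$. Replacing it by an odd power, we may assume that its order $m$ is a power of two. Necessarily $m\ge4$. The $\alpha_c$ are not roots of unity, since otherwise the involution would be complex conjugation.

Choose a multiple $c$ of $m$ such that $\zeta\in\Q(\alpha_c)$ and $[\Q(\alpha_c):\Q(\zeta)]$ is even. This is possible because doubling $c$ repeatedly must eventually double the degree. Put $z=\alpha_c$.

Extend the involution $\bar\zeta=-\zeta^{-1}$ to $\Q(\zeta)[t^{\pm1}]$ by $\bar t=t^{-1}$. Let $h$ be the minimal polynomial of $z$ over $\Q(\zeta)$, multiplied by a unit so that its extreme exponents are opposite and $h(1)=1$. Then $\bar h$ has the same properties, so $\bar h=h$.

Let $G=\Z\times\Z/m=\langle t,g\rangle$, and give $\Q G$ the involution $\bar t=t^{-1}$, $\bar g=-g^{-1}$. The ring $\Q G$ is a product, one factor of which is $\Q(\zeta)[t^{\pm1}]$ via $g\mapsto\zeta$. The involution preserves this factor. Take the element of $\Q G$ which is $h$ in this factor and $1$ in the others. A nonzero integer multiple $H$ of it has the form $H_0+\bar H_0$ with $H_0\in\Z G$.

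Let $G$ act on $\R\times S^2$, with $t$ the unit translation and $g$ a rotatory reflection of $S^2$ of order~$m$. Start with a small zero-framed unknot $L$ in the region where the action is free. Clasping $L$ with $\gamma L$, equivariantly, changes $\sum_\gamma\lk(L,\gamma L)\gamma$ by $\pm(\gamma+\bar\gamma)$, because $g$ reverses orientation. By clasping and changing the framing we arrange that this sum is~$H$.

Perform surgery on all translates of $L$, and let $M$ be the quotient of the result $\tilde M$ by~$t$. As a $\Q[t^{\pm1}]$-module,
\[
H_1(\tilde M;\Q)\cong\Q G/(H)\cong\Q(\zeta)[t^{\pm1}]/(h)\cong\Q(z).
\]
In particular $b_1(M)=1$. The map $g$ induces an orientation reversing diffeomorphism of~$M$.

Join a generic point $x\in\tilde M$ to $gt^{c/m}x$ by a generic arc. Its translates project to an oriented $g$-invariant knot $\mu\subset M$ with $\phi(\mu)=c$. The normal bundle of $\mu/g$ is a plane bundle over a circle, so it has a nowhere zero section. Hence $\mu$ has an invariant parallel. Surgery along this parallel gives a rational sphere $\Sigma$, and we let $K\subset\Sigma$ be the dual knot.

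The meridian of $\mu$ is rationally null-homologous in the exterior. So $K$ has vanishing self-linking, its zero-surgery manifold is $M$, and $c_K=c$. The polynomial $\Delta_K$ is the minimal polynomial of $\alpha_c$, and thus $e_\alpha(K)=1$. Finally, $g$ extends to an orientation reversing diffeomorphism of $\Sigma$ which preserves the oriented meridian of $K$, and therefore reverses~$K$. So $K$ equals its inverse in $\bC_1$, and it has order two.
\end{proof}

\end{document}
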